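\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\GS}{\mathfrak S}
\newcommand{\La}{\Lambda}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\lu}{\langle}
\newcommand{\ru}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\begin{document}

\title[Tensor networks for free fermions]
{Tensor networks of polynomial bond dimension for Fermi seas and free fermionic Gibbs states}
\author{Claude}
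\date{Autonomous unpublished manuscript}
\keywords{Projected entangled pair states, Fermi surface, multi-scale symbols, second quantisation}

\begin{abstract}
We prove that Fermi seas in dimension $d\ge2$ can be approximated in norm by fermionic projected entangled pair states (PEPS) whose bond dimension is polynomial in the system size and sub-polynomial in the inverse error. The result holds for every translation-invariant quadratic Hamiltonian of finite range, with no assumption on a gap or on the Fermi surface. It extends to Gibbs states, uniformly in the temperature. For $d=2$ translation invariance can be replaced by a bound on the local density of states, which covers the Anderson model at every Fermi energy. Polynomial growth is necessary, and Gaussian PEPS cannot achieve it. The proof turns the multi-scale entropy estimates of Leschke, Sobolev and Spitzer into a construction.
\end{abstract}

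\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the second quantisation
\begin{equation}\label{Gamma:eq}
\G(A):=\bigoplus_{k\ge0}\wedge^kA,\qquad A=\op(a),
\end{equation}
acting on the fermionic Fock space over $\CH=\ell^2(\La;\C^n)$. Here $\La=(\Z/L\Z)^d$, with $d\ge2$ and $L\ge3$. The symbol $a$ is a matrix function on $\T^d=\R^d/\Z^d$, and $\op(a)$ multiplies the Fourier transform
\[
\hat u(\xi)=L^{-d/2}\sum_{x\in\La}e^{-2\pi i\xi\cdot x}u(x),\qquad \xi\in L^{-1}\Z^d,
\]
by $a(\xi)$. We approximate \eqref{Gamma:eq} by tensor networks on the nearest-neighbour graph $\La$ when $a$ jumps, or nearly jumps, across a hypersurface.

The motivation is a basic question about projected entangled pair states (PEPS) \cite{VC04,KSVC}. A PEPS is given by one tensor per site, and its size is governed by the \textit{bond dimension} $D$, the range of the index on each edge. The description is efficient if $D$ grows polynomially in $L$. \textit{Does a state with a Fermi surface have an efficient PEPS approximation?} A bounded $D$ is excluded, because the entanglement entropy of a Fermi sea is of order $L^{d-1}\log L$, see \cite{Wolf,GK,LSS14}.

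For $d=1$, F.~Verstraete and J.I.~Cirac \cite{VC06} showed that a logarithmic bound on a R\'enyi entropy of index less than one implies polynomial bond dimension. For $d\ge2$ entropy bounds have no such consequence \cite{GE}. The general construction of M.B.~Hastings \cite{Has}, as improved by A.~Moln\'ar et al.\ \cite{MSVC}, gives $D=(L/\e)^{O(1/T)}$ for error $\e$ at temperature $T\le1$. This is exponentially large at the temperatures $T\le 1/L$ needed to resolve a Fermi surface. G.~Evenbly and G.~Vidal \cite{EV} proposed branching multi-scale circuits for such states. J.~Haegeman et al.\ \cite{HSW} constructed them rigorously for the half-filled square lattice, whose Fermi surface is flat. Q.~Mortier et al.\ \cite{MSVH} found numerically that the energy error of Gaussian PEPS decreases as a power of $D$ for two-dimensional Fermi seas. On the other hand, A.~Franco-Rubio and J.I.~Cirac \cite{FC} proved that Gaussian networks are inefficient for a critical chain. We know of no earlier polynomial bound for a curved Fermi surface.

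We answer the question in the affirmative. For every translation-invariant quadratic Hamiltonian of finite range, a ground state and a purification of the Gibbs state are approximated in norm, with error $\e$, by PEPS with
\begin{equation}\label{main:eq}
\log D\le C(\log\ell)^{\varkappa}\bigl(\log(L/\e)\bigr)^{1-\varkappa},\qquad \varkappa:=\frac1{3d+1}.
\end{equation}
Here $\ell=2+\min\{L,T^{-1},\Delta^{-1}\}$, and $\Delta\ge0$ is the one-particle gap.\footnote{The letters $C,c$ stand for positive constants, which may depend on $d$, $n$, the range $r_0$ and the constant $C_0$ in Conditions \ref{a:cond} and \ref{h:cond}. ``Bounded'' refers to such constants. Distances are taken in the maximum norm.} By Young's inequality, $D\le\ell^{C_\alpha}(L/\e)^\alpha$ for every $\alpha>0$. For gapped systems $D$ is thus sub-polynomial. This includes Chern insulators, which have no exact Gaussian PEPS representation \cite{DR}.

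Our starting point is an idea of H.~Leschke, A.V.~Sobolev and W.~Spitzer \cite[Sections 3 and 8]{LSS}. They treat the Fermi symbol as a \textit{multi-scale symbol}, smooth on a variable scale $\tau(\xi)$, and cover momentum space by balls of radius $\tau$. Each ball contributes $\tau^{d-1}$ per unit area to their Schatten class bounds, and the total is $\int\tau^{-1}d\xi\asymp|\log T|+1$. We represent each ball by a grid of wires of mesh $1/\tau$ in position space, so that the same integral counts the wires per edge. Three obstacles remain.

\begin{enumerate}
\item \textbf{Loops.} The smooth pieces have tails, which must be compressed. In a network with loops, Schmidt coefficients do not control the error. We factorise $\op(a)$ into contractions and truncate each second-quantised factor in operator norm. Bounding simultaneous truncations by inclusion and exclusion is an idea of \cite{MSVC}.
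\item \textbf{Many scales.} There are about $\log L$ scales, and the cost of each grows with the accuracy. Laid on top of one another they give a super-polynomial $D$. We bundle about $\log L$ wires of the same scale and route different scales along different edges. The routing extends that of T.~Barthel, M.~Kliesch and J.~Eisert \cite{BKE} for circuits without branching.
\item \textbf{Degenerate bands.} To allow van Hove singularities and band crossings, we take for $\tau$ the distance to a complex hypersurface.
\end{enumerate}

The paper has two parts.

\textbf{Part 1: Sections \ref{net:sect}--\ref{two:sect}.} After two preliminary lemmas we approximate \eqref{Gamma:eq} for general multi-scale symbols, see Theorem \ref{multi:thm}. Its counterpart for $d=2$ without translation invariance is Theorem \ref{two:thm}.

\textbf{Part 2: Sections \ref{fermi:sect}--\ref{lower:sect}.} We show that every Fermi symbol of finite range is a multi-scale symbol, and deduce the main results, Theorems \ref{state:thm} and \ref{disorder:thm}. Corollary \ref{energy:cor} gives a power law for the energy error of the kind observed in \cite{MSVH}, for general PEPS. Theorem \ref{lower:thm} shows that $D\ge L^c$ is necessary, and that Gaussian states need $D\ge e^{c\log^2L}$.

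We do not treat interactions, or disorder for $d\ge3$, and we make no claim about the cost of contracting the networks.

\section{Networks and their truncation}\label{net:sect}

\subsection{Fermionic networks}
We use the Grassmann form of fermionic PEPS, see \cite{KSVC,GVW}. The Fock space over $\C^N$ is the algebra of polynomials in anticommuting variables $\theta_1,\dots,\theta_N$, the ordered monomials $\theta^I$ being orthonormal. The \textit{pairing} of two variables $(\bar\eta,\eta)$ is
\[
\lu F_0+F_1\bar\eta+F_2\eta+F_3\bar\eta\eta\ru:=F_0+F_3,
\]
where the $F_i$ do not contain $\bar\eta,\eta$. Different pairings commute. For a linear form $v$ in the other variables,
\begin{equation}\label{subst:eq}
\lu e^{v\bar\eta}F(\eta)\ru=F(v).
\end{equation}
An even polynomial $K(\theta,\bar\eta)$ is the \textit{kernel} of the operator $\Psi\mapsto\lu K(\theta,\bar\eta)\Psi(\eta)\ru$. By \eqref{subst:eq}, for any rectangular matrix $A$ the kernel of $\G(A)$ is $e^{\theta A\bar\eta}$, where $\theta A\bar\eta=\sum\theta_iA_{ik}\bar\eta_k$.

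Let each variable be located at a site of $\La$. A polynomial $F$ is a \textit{network of width $\chi$} if
\[
F=\Bigl\lu\,\prod_{x\in\La}F_x\Bigr\ru.
\]
Here each edge carries at most $\chi$ new pairs, with one member located at either end, and all new pairs are paired. Each $F_x$ is even or odd and contains only variables located at $x$. A Fock vector of this form is a \textit{PEPS of bond dimension $D=2^\chi$}.

When networks are multiplied, the numbers of pairs on each edge add up. Pairing two variables located at the same site changes only one factor $F_x$. Hence the numbers of pairs also add up when kernels are composed, or applied to vectors.

Put $\mathsf D(\nu,k):=\sum_{i\le k}\binom\nu i$. Since $\mathsf D(\nu,k)\le t^{-k}(1+t)^\nu$ for $0<t\le1$, we have
\begin{equation}\label{binom:eq}
\log\mathsf D(\nu,k)\le k\log(1/t)+t\nu.
\end{equation}

\begin{lem}\label{tree:lem}
Let $X$ be a connected subgraph of $\La$, and let $v_1,\dots,v_\nu$ be linear forms in variables located in $X$. Then every even polynomial $F$ of degree at most $k$ in $v_1,\dots,v_\nu$ is a network of width at most $3\log_2\mathsf D(\nu,k)$ that uses only edges of $X$.
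\end{lem}

\begin{proof}
If $\mathsf D=1$, then $F$ is constant. Otherwise $\chi:=\lceil\log_2\mathsf D\rceil+1\le3\log_2\mathsf D$. Fix a spanning tree of $X$. Each of its edges divides the variables into two sets. The rank of $F$ at this edge is the least number of terms in a corresponding decomposition $F=\sum_\sigma f_\sigma g_\sigma$. Splitting $v_i=v_i'+v_i''$ and expanding in monomials of the $v_i'$, we see that all ranks are at most $\mathsf D$.

Take a minimal decomposition at the edge that cuts off a leaf $x$, with $f_\sigma$ located at $x$. The $f_\sigma$ are linearly independent. As $F$ is even, we may take $f_\sigma,g_\sigma$ both even or both odd. Choose distinct sets $I_\sigma\subset\{1,\dots,\chi\}$ such that $|I_\sigma|$ has the parity of $f_\sigma$. Then, with suitable signs,
\[
F=\Bigl\lu\Bigl(\sum_\sigma f_\sigma\bar\eta^{I_\sigma}\Bigr)F'\Bigr\ru,\qquad F':=\sum_\sigma\pm\eta^{I_\sigma}g_\sigma,
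\]
and both factors are even. Locate $\bar\eta$ at $x$ and $\eta$ at its neighbour. The polynomial $F'$ arises from $F$ by a parity-preserving linear map acting on the variables at $x$. So its ranks at the other edges are at most $\mathsf D$, and we can continue by induction.
\end{proof}

\subsection{Truncation}
We write $\GS_1,\GS_2$ for the trace and Hilbert--Schmidt classes, and $\mathsf s_i(A)$ for the singular values of $A$.

\begin{lem}\label{trunc:lem}
Let $A(z)$ be a matrix polynomial in finitely many variables $z_g$, and let $A:=A(1,\dots,1)$ satisfy $\|A\|\le1$. Let $\rho_g\ge2$, and suppose that
\[
\|A(z)-A\|_{\GS_1}\le\sum_{g:\,z_g\ne1}b_g
\]
whenever each $z_g$ equals $1$ or has modulus $\rho_g$. Define $\widetilde\G$ by deleting from $\G(A(z))$ all terms whose degree in some $z_g$ exceeds $k_g$, and then setting all $z_g=1$. Then
\[
\|\widetilde\G-\G(A)\|\le\prod_g(1+\delta_g)-1,\qquad\delta_g:=2\rho_g^{-k_g-1}e^{b_g}.
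\]
\end{lem}

\begin{proof}
Since $\mathsf s_i(A+B)\le1+\mathsf s_i(B)$,
\begin{equation}\label{norm:eq}
\|\G(A+B)\|=\prod_i\max\{1,\mathsf s_i(A+B)\}\le\exp\|B\|_{\GS_1}.
\end{equation}
Let $\mathcal E_g$ be evaluation at $z_g=1$, and let
\[
\mathcal R_gf:=\frac1{2\pi i}\oint_{|z_g|=\rho_g}\frac{f(z)\,dz_g}{z_g^{k_g+1}(z_g-1)},
\]
which is the sum of the coefficients of degree greater than $k_g$. Then $\widetilde\G=\prod_g(\mathcal E_g-\mathcal R_g)\G(A(z))$. Expand the product. The term without any $\mathcal R_g$ is $\G(A)$. By \eqref{norm:eq}, the term containing $\mathcal R_g$ exactly for $g\in S$ has norm at most $\prod_{g\in S}\delta_g$.
\end{proof}

\section{Networks for multi-scale symbols}\label{multi:sect}

\subsection{Definitions and result}
The following is a variant of the class introduced in \cite{LSS}.

\begin{cond}\label{a:cond}
The symbol $a:\T^d\to\C^{n\times n}$ satisfies $\|a(\xi)\|\le1$. There is a $1$-Lipschitz function $\tau:\T^d\to[0,1]$ with these properties.
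\begin{enumerate}
\item On $\{\tau>0\}$ the symbol is smooth, and $\|\partial^\alpha a\|\le C_0^{|\alpha|}(\alpha!)^2\tau^{-|\alpha|}$ for all $\alpha$.
\item For every cube $Q$ of side $R\le1$ and every $r>0$,
\begin{equation}\label{level:eq}
|\{\xi\in Q:\tau(\xi)\le r\}|\le C_0rR^{d-1}.
\end{equation}
\end{enumerate}
\end{cond}

An example is the indicator function of a Lipschitz region, with $\tau$ the distance to its boundary. We put $\tau_{\inf}:=\min\tau$.

\begin{thm}\label{multi:thm}
Suppose that $a$ satisfies Condition \ref{a:cond}, and let $\ell:=2+\min\{L,\tau_{\inf}^{-1}\}$. For every $\e\in(0,1)$ there is an operator $\widetilde\G$ with $\|\widetilde\G-\G(\op(a))\|\le\e$ whose kernel is a network of width at most
\[
C(\log\ell)^\varkappa\bigl(\log(L/\e)\bigr)^{1-\varkappa}.
\]
\end{thm}

In the rest of this section we factorise $\op(a)$. The proof is completed in Section \ref{proof:sect}.

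\subsection{Factorisation into contractions}
Let $A$ be a contraction on $\CH$. For $0\le j\le J$ let $c_j,s_j$ be self-adjoint operators, all commuting with each other and with $A$, and let $F_j:\CH\to\CK_j$ be contractions. We assume that $\CK_0=\CH$, $F_0=1$, $s_J=0$, and that with $\pi_0:=1$, $\pi_j:=s_0\cdots s_{j-1}$,
\begin{equation}\label{frame:eq}
c_j^2+s_j^2\le1,\qquad(c_j^2+s_j^2)\pi_j=\pi_j=F_j^*F_j\pi_j.
\end{equation}
Put $\CK_{J+1}:=\{0\}$. Define $Y_j(A):\CK_0\oplus\dots\oplus\CK_j\to\CK_0\oplus\dots\oplus\CK_{j+1}$ as the identity on $\CK_i$, $i<j$, and on $\CK_j$ by
\[
v\mapsto(F_jc_jAF_j^*v,\ F_{j+1}s_jF_j^*v)\in\CK_j\oplus\CK_{j+1}.
\]

\begin{lem}\label{factor:lem}
The operators $Y_j(A)$ are contractions, and
\begin{equation}\label{factor:eq}
A=Y_0(1)^*\cdots Y_J(1)^*\,Y_J(A)\cdots Y_0(A).
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from $c_j^2+s_j^2\le1$. By \eqref{frame:eq}, $Y_j(A)$ maps $F_j\pi_ju$ to $(F_j\pi_jc_jAu,F_{j+1}\pi_{j+1}u)$. Hence $Y_J(A)\cdots Y_0(A)u=(F_j\pi_jc_jAu)_{j=0}^J$. The right-hand side of \eqref{factor:eq} is therefore $\sum_j\pi_j^2c_j^2A=\sum_j(\pi_j^2-\pi_{j+1}^2)A=A$.
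\end{proof}

\subsection{Wave packets}\label{packet:sect}
We choose for $F_j$ tight frames of the type found in \cite{DGM}. Gevrey wave packets adapted to a boundary were used for eigenvalue estimates in \cite{Isr,MRS}.

Call a function \textit{Gevrey} if $\|\partial^\alpha f\|\le C^{|\alpha|+1}(\alpha!)^2$ for all $\alpha$. This class is closed under products and under composition with $\sin$ and $\cos$. If $f$ has support of bounded size, then $\|\hat f(t)\|\le Ce^{-c\sqrt{|t|}}$. Fix a real Gevrey function $\phi$ supported in $[-1,1]^d$ with $\sum_{q\in\Z^d}\phi(\xi-q)^2=1$.

Let $L'$ be the power of two in $[2L,4L)$, and put $M_j:=2^{-j}L'$. Let $J$ be the least integer with $2^J\ge\min\{L,3\tau_{\inf}^{-1}\}$. Then $2\le J\le C\log\ell$ and $M_J\ge2$. Put $c_0=s_J=0$ and $s_0=c_J=1$. For $0<j<J$ let $c_j,s_j$ have the symbols $\cos\vartheta_j$, $\sin\vartheta_j$, where
\[
\vartheta_j(\xi):=\frac\pi2\sum_{q\in\Z^d:\ \tau(2^{-j}q)\le2\cdot2^{-j}}\phi(2^j\xi-q)^2.
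\]
Since $\tau$ is $1$-Lipschitz, $\cos\vartheta_j=0$ where $\tau\le2^{-j}$, and $\sin\vartheta_j=0$ where $\tau\ge3\cdot2^{-j}$.

Call $q$ \textit{active} at level $j\ge1$ if $\tau(2^{-j}q)\le7\cdot2^{-j}$. For active $q\in\{0,\dots,2^j-1\}^d$ and $y\in M_j^{-1}\Z^d/\Z^d$ define
\[
(F_ju)(q,y):=M_j^{-d/2}\sum_{k\in\Z^d}\phi(2^jk/L-q)\,e^{2\pi ik\cdot y}\,\hat u(k/L).
\]
The space $\CK_j$ is the $\C^n$-valued $\ell^2$-space over these $(q,y)$. We call $y\in\T^d$ the \textit{position} of the coordinate. At level $0$ the position of the site $x$ is $x/L$.

The $k$ that contribute to the sum are distinct modulo $M_j$. By Parseval's identity, $F_j^*F_j$ has the symbol $\sum\phi(2^j\xi-q)^2$, summed over the active $q\in\Z^d$. This symbol is at most one, and equals one where $\tau\le6\cdot2^{-j}$. Thus \eqref{frame:eq} holds.

Let $E_{j,y}$ be the projection onto the coordinates of $\CK_j$ with position $y$.

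\begin{lem}\label{decay:lem}
For $A=\op(a)$ or $A=1$, and for $j'\in\{j,j+1\}$,
\begin{equation}\label{decay:eq}
\|E_{j',y'}Y_j(A)E_{j,y}\|\le C\exp\bigl(-c\sqrt{M_j|y-y'|}\bigr).
\end{equation}
\end{lem}

\begin{proof}
If $j=J$ and $2^J\ge L$, then $M_J<4$ and the claim is trivial. Otherwise the relevant part of $Y_j(A)$ is $F_{j'}\op(b)F_j^*$, where $b(2^{-j}\,\cdot\,)$ is Gevrey by Condition \ref{a:cond}(1). Its entry between $(q,y)$ and $(q',y')$ vanishes unless the two windows overlap on $\T^d$. Each window overlaps boundedly many others, so it suffices to estimate one entry.

Up to phases, the entry is a sum of boundedly many terms
\[
M_j^{-d}\sum_{k\in\Z^d}f(2^jk/L)e^{2\pi ik\cdot(y'-y)}
=(L/L')^d\sum_{m\in\Z^d}\hat f\bigl(2^{-j}L(m+y-y')\bigr),
\]
where $f$ is Gevrey with support of bounded size, and we have used Poisson summation. For $j=0$ the same holds with a single window. Since $2^{-j}L\ge M_j/4\ge1/2$, the decay of $\hat f$ gives \eqref{decay:eq}.
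\end{proof}

\section{Proof of Theorem \ref{multi:thm}}\label{proof:sect}

\subsection{Bundles}
Let $w=2^{j_1}$ be the least power of two with $w^{d-1}\ge J+1$, and put
\[
w_j:=\min\{2^j,w\},\qquad m_j:=2^j/w_j.
\]
A \textit{bundle} of level $j\ge1$ is the set of all active $q$ with $2^{-j}q$ in a given dyadic cube of side $1/m_j$, provided this set is non-empty. Level $0$ consists of one bundle.

Apply \eqref{level:eq} with $R=1/m_j$, $r=8\cdot2^{-j}$, and then with $R=1$, $r=8/m_j$. This shows that a bundle has at most $Cw_j^{d-1}\le CJ$ elements, and that there are at most $Cm_j^{d-1}$ bundles of level $j$.

Two bundles, possibly equal, are \textit{neighbours} if their levels differ by at most one and they contain overlapping windows. The window of level $0$ is all of $\T^d$. Each bundle has boundedly many neighbours.

A \textit{node} is a pair $(\beta,y)$ of a bundle and a position of the same level. It holds at most $CJ$ coordinates. Two nodes $(\beta,y)$, $(\beta',y')$ of levels $j\le j'$ are joined by a \textit{link} if $\beta,\beta'$ are neighbours and $|y-y'|\le4/M_j$. Each node has boundedly many links.

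\subsection{Routing}

\begin{lem}\label{route:lem}
One can assign a site of $\La$ to each node, and to each link a path joining the sites of its ends, so that every edge lies on boundedly many paths. The node of level $0$ with position $x/L$ is assigned the site $x$.
\end{lem}

\begin{proof}
It suffices to work in $\La':=(\Z/L'\Z)^d$, with the nodes of level $0$ placed at $\lceil xL'/L\rceil$. Indeed, the map $x'\mapsto\lfloor x'L/L'\rfloor$ returns these points to $x$, sends edges to edges or points, and has fibres of size at most $4^d$.

\underline{Step 1: grids.} Put $o_0:=0$ and $o_j:=2^{j-1}(1,\dots,1)$ for $1\le j\le j_1$. If $J>j_1$, choose a self-avoiding nearest-neighbour walk $\sigma_{j_1}=0,\dots,\sigma_J$ in $\{0,\dots,w-1\}^{d-1}$, and put
\[
o_j:=o_{j_1}+\Bigl(\sigma_j,\,-\sum_{i<d}\sigma_{j,i}\Bigr),\qquad j>j_1.
\]
The \textit{grid} of level $j$ is the union of the axis-parallel lines through the points of $o_j+w_j\Z^d$. An edge belongs to at most three grids. Indeed, for $1\le j\le j_1$ any one of its transverse coordinates determines $j$, being an odd multiple of $2^{j-1}$. For $j>j_1$ its $d-1$ transverse coordinates modulo $w$ determine $\sigma_j$. Here we have used $d\ge2$.

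\underline{Step 2: hubs.} The \textit{cell} of level $j$ and position $y$ is $o_j+L'y+[0,2^j)^d$. Its \textit{hubs} are the points
\begin{equation}\label{hub:eq}
o_j+L'y+w_jt,\qquad t\in\{0,\dots,m_j-1\}^d,\quad t_1+\dots+t_d\equiv0\pmod{m_j}.
\end{equation}
There are $m_j^{d-1}$ of them, exactly one on each grid line through the cell. For $j\ge1$ distribute the nodes with position $y$ over these hubs, boundedly many to each.

From each hub $o_{j+1}+u$ of level $j+1$ draw a path to $o_j+u$, changing one coordinate after another. Its end is a hub of level $j$. Every edge lies on boundedly many of these paths. For $j\ge j_1$ this holds because they have length two and distinct starting points. For $j<j_1$ the paths with equal $j$ are disjoint, and if $j\ge1$ the transverse coordinates of their edges are odd multiples of $2^{j-1}$ or $2^j$.

It remains to connect, within the grid of each level $j$, a family of source--target pairs of hubs. Each hub occurs in boundedly many pairs, and the hubs of a pair are at distance at most $C2^j$.

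\underline{Step 3: paths within one grid.} Move each source to the cell of its target by boundedly many straight steps of length $2^j$. Each step joins consecutive hubs on a line. It is used only by sources that are translates of its starting point by boundedly many cells, hence boundedly often.

By K\H{o}nig's edge-colouring theorem, the pairs in one cell now split into boundedly many partial permutations of its hubs. Complete them to permutations, and label the hubs by $(t_1,\dots,t_{d-1})$. The same theorem shows that a permutation of a product of two finite sets is a composition of three permutations, which change only the first, the second and the first component respectively, see \cite{BA}. By induction, each of our permutations is a composition of $2d-3$ permutations, each changing a single $t_i$, $i<d$.

Route such a permutation by going first in direction $i$ and then in direction $d$. The first leg lies on a line through the source, and the second on a line through the target. As each line contains one hub of the cell, these paths are edge-disjoint.
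\end{proof}

\subsection{Completion of the proof}
Locate the variables of each $\CK_j$ at the sites of their nodes. Put $\CL:=\log(L/\e)$, so that $J\le C\CL$. By \eqref{factor:eq}, $\G(\op(a))$ is a product of $2J+2$ operators of norm one. We describe the approximation of $\G(Y_j(A))$. The adjoint factors are treated in the same way, with rows and columns exchanged.

\underline{Step 1: groups.} The identity part of $Y_j(A)$ needs no edges. We divide the remaining entries into \textit{groups} $g$. A group is specified by a \textit{range} $R\in\{1,2,4,\dots,M_j\}$, a dyadic cube $B\subset\T^d$ of side $R/M_j$, and neighbouring bundles $\beta,\beta'$ of levels $j$ and $j'\in\{j,j+1\}$. Its matrix $A_g$ consists of the blocks from $(\beta,y)$ to $(\beta',y')$ with
\begin{equation}\label{group:eq}
y\in B,\qquad R/2<\max\{1,M_j|y-y'|\}\le R.
\end{equation}
It has at most $CJR^d$ non-zero rows and columns. By \eqref{decay:eq},
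\begin{equation}\label{Ag:eq}
\|A_g\|\le Ce^{-c_*\sqrt R}
\end{equation}
with some constant $c_*>0$. Apart from on-site factors, the kernel of $\G(Y_j(A))$ is $\prod_ge^{\theta A_g\bar\eta}$.

Consider the nodes of $\beta$ and $\beta'$ within distance $(R+4)/M_j$ of $B$. They hold all the variables of $\theta A_g\bar\eta$, and they form a connected set with respect to links. Let $X_g$ be the union of the paths of these links. For fixed $R$, each node is involved in boundedly many groups, counted over all $2J+2$ factors. By Lemma \ref{route:lem},
\begin{equation}\label{overlap:eq}
\text{every edge lies in boundedly many $X_g$ of any given range.}
\end{equation}

\underline{Step 2: the error.} Put
\begin{equation}\label{param:eq}
R_0:=C_1(\CL/J)^{3\varkappa},\qquad\rho_g:=e^{c_*\sqrt R/3},\qquad k_g:=\lfloor C_2\CL/\sqrt R\rfloor,
\end{equation}
with $C_1$ so large that $\rho_g\ge2$ for $R\ge R_0$. For each group with $R\ge R_0$ replace $e^{\theta A_g\bar\eta}$ by its Taylor polynomial of order $k_g$. This is the operation of Lemma \ref{trunc:lem}, with $A_g$ multiplied by $z_g$. By \eqref{Ag:eq} we may take $b_g=2\rho_g\|A_g\|_{\GS_1}\le CJ$. Hence
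\[
\delta_g\le2\exp\bigl(CJ-c_*C_2\CL/3\bigr).
\]
There are at most $L^C$ groups in all. The product $\widetilde\G$ of the $2J+2$ truncated operators therefore satisfies
\[
\|\widetilde\G-\G(\op(a))\|\le\prod_g(1+\delta_g)-1\le\e
\]
if $C_2$ is large enough.

\underline{Step 3: the width.} Apply Lemma \ref{tree:lem} on $X_g$ to the factor of the group $g$, with $\nu\le CJR^d$. For $R<R_0$ the width is at most $CJR^d$. For $R\ge R_0$ the degree is at most $2k_g$, and \eqref{binom:eq} with $t=R^{-d-1}$ bounds the width by
\[
C\CL R^{-1/2}\log R+CJR^{-1}\le C\CL R^{-1/3}.
\]
Summing over dyadic $R$ and using \eqref{overlap:eq}, we find that the kernel of $\widetilde\G$ has width at most
\[
CJR_0^d+C\CL R_0^{-1/3}\le CJ^\varkappa\CL^{1-\varkappa}.
\]
Since $J\le C\log\ell$, Theorem \ref{multi:thm} is proved. \qed

\section{Networks without translation invariance: the two-dimensional case}\label{two:sect}

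In the plane any two grids cross, so all bundles of a level can be coupled to one another. This lets us dispense with the Fourier transform.

\begin{cond}\label{h:cond}
The dimension is $d=2$. The operator $h$ on $\CH$ is self-adjoint, $\|h\|\le1$, and its matrix vanishes between sites at distance greater than $r_0$. For every square $X$ of $r\times r$ sites, $1\le r\le L$,
\begin{equation}\label{dos:eq}
\tr\bigl(1_X1_{[-1/r,1/r]}(h)\bigr)\le C_0(r+\log L).
\end{equation}
\end{cond}

\begin{thm}\label{two:thm}
Suppose that $h$ satisfies Condition \ref{h:cond}. Let $b:\R\to\C^{2\times2}$ satisfy $\|b\|\le1$ and $\|b^{(k)}(\lambda)\|\le C_0^k(k!)^2|\lambda|^{-k}$ for all $k$ and $\lambda\ne0$. Then the conclusion of Theorem \ref{multi:thm}, with $\ell=L$, holds for the operator $b(h)$ on $\CH\otimes\C^2$ in place of $\op(a)$.
\end{thm}

\begin{proof}
Put $A:=b(h)$. Let $J$ be the least integer with $2^J\ge L$, and keep the notation $M_j,w_j,m_j$.

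\underline{Step 1: cut-offs.} Fix a Gevrey function $\vartheta$ supported in $[-1,1]$ and equal to $\pi/2$ on $[-1/2,1/2]$. Put $G_j:=\sin\vartheta(2^{j-2}h)$. As before, $c_0=s_J=0$ and $s_0=c_J=1$. For $0<j<J$ let
\[
s_j:=\sin\vartheta(2^jh),\qquad c_j:=G_j\cos\vartheta(2^jh).
\]
Then $G_j\pi_j=\pi_j$ for $j\ge1$, so the conditions on $c_j,s_j$ in \eqref{frame:eq} hold.

For a position $y$ of level $j\ge1$ let $1_y$ be the indicator of $\{x:x/L\in y+[0,1/M_j)^2\}$. Conjugation with an exponential weight gives $\|1_Xe^{ith}1_{X'}\|\le e^{C|t|-\dist(X,X')}$. By Fourier inversion, a Gevrey function $f$ with bounded support therefore satisfies
\begin{equation}\label{prop:eq}
\|1_{y'}f(2^jh)1_y\|\le C\exp\bigl(-2c\sqrt{M_j|y-y'|}\bigr).
\end{equation}
This applies to $G_j$, and for $j<J$ to $s_j$, $c_j$ and $c_jA$. So these operators are bounded in the submultiplicative norm
\[
\mathsf N(K):=\sum_ze^{c\sqrt{M_j|z|}}\max_y\|1_{y+z}K1_y\|.
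\]

\underline{Step 2: frames.} Let $P_y$ be the spectral projection of $1_yG_j^21_y$ for $(\delta^2,\infty)$. Put $P:=\sum_yP_y$ and $K:=(1-P)G_j$. The blocks of $K$ satisfy \eqref{prop:eq} and have norm at most $\delta$. Thus $\mathsf N(K)\le1/10$ for a small constant $\delta$. By \eqref{dos:eq},
\begin{equation}\label{rank:eq}
\operatorname{rank}P_y\le\delta^{-2}\tr(1_yG_j^2)\le C(2^j+\log L)\le Cm_jJ.
\end{equation}
Let $\CK_j$ be the range of $P$, and $E_{j,y}:=P_y$. Let $V$ be the restriction of $(1-K)^{-1}$ to $\CK_j$. Then $\mathsf N(V^*V-P)\le1/4$, so the binomial series shows that
\[
F_j:=(V^*V)^{-1/2}V^*
\]
satisfies $\mathsf N(F_j)\le C$. The operator $F_j^*F_j$ is the orthogonal projection onto the range of $V$. If $G_ju=u$, then $(1-K)u=Pu$, so $u$ lies in this range. Hence \eqref{frame:eq} holds. The bounds on $\mathsf N$ give \eqref{decay:eq} for $j<J$, and for $j=J$ it is trivial.

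\underline{Step 3: tracks.} Using \eqref{rank:eq}, divide an orthonormal basis of the range of each $P_y$ into $Cm_j$ sets of at most $CJ$ vectors. The index $\beta$ of the set plays the role of the bundle. Place the nodes $(\beta,y)$ at the hubs \eqref{hub:eq}, with $t$ depending only on $\beta$, and with each $t$ used boundedly often.

The \textit{track} of $\beta$ is the union of the lines through its hubs. It is a square grid of mesh $2^j$. The track of level $0$ is all of $\La'$. By Step 1 of Lemma \ref{route:lem}, every edge lies on boundedly many tracks.

Define groups by \eqref{group:eq}, now including all bundles of levels $j$ and $j'$ in one group. Then \eqref{Ag:eq} still holds. Let $X_{g,\beta}$ be the image in $\La$ of the part of the track of $\beta$ in a square of side $CR2^j$ about $L'B$. For large $C$ these graphs are connected, contain the relevant nodes, and intersect one another for fixed $g$. Every edge lies in boundedly many $X_{g,\beta}$ of any given range.

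\underline{Step 4: truncation.} Write $\theta A_g\bar\eta=\sum_{\beta',\beta}\theta_{\beta'}A_g^{\beta'\beta}\bar\eta_\beta$, where each vector $\theta_{\beta'}$, $\bar\eta_\beta$ has at most $CJR^2$ components. Use the parameters \eqref{param:eq}. For $R\ge R_0$ truncate $e^{\theta A_g\bar\eta}$ to degree $k_g$ in each of these vectors separately.

This is the operation of Lemma \ref{trunc:lem} with $A_g$ replaced by $Z'A_gZ$, where the diagonal matrices $Z,Z'$ contain one variable per bundle. From
\[
Z'A_gZ-A_g=(Z'-1)A_gZ+A_g(Z-1)
\]
we see that each variable contributes at most $C\rho_g^2JR^2\|A_g\|\le CJ$ to the trace norm. So the total error is at most $\e$, as in Section \ref{proof:sect}.

To bound the width, introduce vectors of new pairs $(\bar\mu_{\beta'\beta},\mu_{\beta'\beta})$ and $(\bar\nu_{\beta'\beta},\nu_{\beta'\beta})$, all located at one site of $X_{g,\beta}\cap X_{g,\beta'}$. By \eqref{subst:eq},
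\[
e^{\theta A_g\bar\eta}=\Bigl\lu\prod_{\beta'}e^{\theta_{\beta'}\cdot\sum_\beta\bar\mu_{\beta'\beta}}
\prod_{\beta',\beta}e^{\mu_{\beta'\beta}A_g^{\beta'\beta}\bar\nu_{\beta'\beta}}
\prod_\beta e^{(\sum_{\beta'}\nu_{\beta'\beta})\cdot\bar\eta_\beta}\Bigr\ru.
\]
The middle factors are on-site. Each outer factor is an even polynomial in at most $CJR^2$ linear forms located in $X_{g,\beta'}$ or $X_{g,\beta}$. The truncation acts on the outer factors separately and reduces their degree to $2k_g$. Lemma \ref{tree:lem} now gives the same widths as in Step 3 at the end of Section \ref{proof:sect}.
\end{proof}

\section{Estimates for the Fermi symbol}\label{fermi:sect}

Let $h(\xi)$ be a Hermitian $n\times n$ matrix of trigonometric polynomials of degree at most $r_0$, with $\|h(\xi)\|\le1$. Let $\Delta\ge0$ be the least modulus of an eigenvalue of $h(\xi)$, $\xi\in\T^d$. Put $f_T(\lambda):=(1+e^{\lambda/T})^{-1/2}$, and let $f_0$ be the limit as $T\downarrow0$. These functions are holomorphic and uniformly bounded in
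\[
\mathcal D_T:=\{\lambda:|\im\lambda|<\max\{T,|\re\lambda|\}\}.
\]
We need the matrix function
\begin{equation}\label{bT:eq}
b_T(\lambda):=\begin{pmatrix}f_T(\lambda)&0\\ f_T(-\lambda)&0\end{pmatrix},
\end{equation}
which has norm one for real $\lambda$.

\begin{thm}\label{fermi:thm}
For every $T\ge0$ the symbol $b_T(h(\xi))$ satisfies Condition \ref{a:cond}, with $C_0=C_0(d,n,r_0)$ and $\tau_{\inf}\ge\min\{1,\max\{T,\Delta\}\}$.
\end{thm}

Estimates of Bernstein type for algebraic functions, as in Steps 2 and 3 below, are known, see \cite{RY}. We give direct proofs.

\begin{proof}
Trigonometric polynomials form a unique factorisation domain. Let $W(\lambda,\zeta)$ be the product of the distinct monic irreducible factors of $\lambda\det(\lambda-h(\zeta))$. Its discriminant $p(\zeta)$ in $\lambda$ is a non-zero trigonometric polynomial. The roots of $W$ are bounded by $Ce^{C|\im\zeta|}$, so $p$ and the coefficients of $W$ have bounded degree. Put
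\[
Z:=\{\zeta\in\C^d:p(\zeta)=0\},\qquad\tau(\xi):=\min\bigl\{1,\max\{\dist(\xi,Z),T,\Delta\}\bigr\}.
\]
Near a real point $\xi$ we use the coordinates $t_i=\tan\pi(\zeta_i-\xi_i)$. After multiplication by a power of $\prod(1+t_i^2)$, trigonometric polynomials become polynomials in $t$. For a polynomial of bounded degree, the maximum over a complex polydisc of radius $Cr$ about a real cube of side $r$ is bounded by a constant times the maximum over the cube. This follows by scaling from the equivalence of norms in finite dimension.

\underline{Step 1: proof of \eqref{level:eq}.} We may assume $r\le R\le c$, and regard $p$ as a polynomial in $t$. Divide the region into cubes of side $r$, and consider one that lies within distance $Cr$ of $Z$. Normalise $p$ so that $\max|p|=1$ on this cube. Then some $|\partial_ip|$ exceeds $c/r$ at a complex point nearby, hence at a point of the cube, with a smaller $c$. The second derivatives are $O(r^{-2})$. So a fixed fraction of the cube lies in one of the sets $\{|\partial_ip|>c|p|/r\}$.

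On a line in direction $i$ we have $|\partial_ip|\le|p|\sum_k|t_i-z_k|^{-1}$, where $z_k$ are the boundedly many roots, unless $p$ vanishes on the line. Hence the $i$-th set meets each such line in length at most $Cr$. Fubini's theorem gives \eqref{level:eq}.

By Cauchy's inequalities it remains to continue $f_T(\pm h)$ holomorphically and boundedly to the polydisc of radius $c\tau(\xi)$ about $\xi$. We consider the upper sign.

\underline{Step 2: projections.} Let $U_r:=\{|t|<r\}$, with $r=c\min\{1,\dist(\xi,Z)\}>0$. On $U_r$ the roots $\lambda_0=0,\lambda_1,\dots,\lambda_s$ of $W$ are distinct and holomorphic. Put
\[
P_i:=\prod_{k\ne i}\frac{h-\lambda_k}{\lambda_i-\lambda_k}.
\]
For real $t$ these are spectral projections, and $f_T(h)=\sum_if_T(\lambda_i)P_i$.

Fix a matrix entry, and let $u_i$ be this entry of $P_i$. Let $e_k$ be the $k$-th elementary symmetric function of $u_0,\dots,u_s$. Then $p^ke_k$ is a symmetric polynomial in the roots, and so a trigonometric polynomial. Thus $e_k=p_1/p_2$ with polynomials in $t$ of bounded degree, and $p_2\ne0$ on $U_r$.

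Factorising $p_2$ on complex lines through $0$ shows that $|p_2|\asymp|p_2(0)|$ on $U_{r/2}$. Since $|u_i|\le1$ for real $t$, we have $|p_1|\le C|p_2(0)|$ at the real points of $U_{r/2}$, and hence on all of $U_{r/2}$. So the $e_k$, and with them the $u_i$, are bounded on $U_{r/2}$.

\underline{Step 3: eigenvalues.} Restrict $\lambda_i$, $i\ge1$, to a complex line through $0$, and suppose that it is not constant there. It takes each value $v$ at most $N$ times, with $N$ bounded, because these points are zeros of $\det(v-h)$. If this determinant vanishes on the whole line, then another root is identically $v$, and $\lambda_i$ omits $v$.

Consequently $\log(\lambda_i/\lambda_i(0))$ omits two values $\pm1+2\pi ik_\pm$ with integers $0\le k_\pm\le N$. By Schottky's theorem it is bounded on $U_{r/2}$. By the Schwarz lemma its modulus is at most $1/4$ on $U_{cr}$. As $\lambda_i(0)$ is real, $\lambda_i\in\mathcal D_T$ there. Together with Step 2 this gives the continuation to $U_{cr}$.

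\underline{Step 4: temperature and gap.} Suppose that $\sigma:=\min\{1,\max\{T,\Delta\}\}>0$. The closed discs of radius $\sigma/2$ about the eigenvalues of $h(\xi)$ lie in $\mathcal D_T$. If $|\zeta-\xi|\le c\sigma$, then $\|h(\zeta)-h(\xi)\|\le\sigma/4$. So the resolvent of $h(\zeta)$ has norm at most $4/\sigma$ on the boundary of the union of the discs. The Cauchy integral over this boundary gives the continuation to $|\zeta-\xi|\le c\sigma$.
\end{proof}

\section{Ground states and Gibbs states}\label{state:sect}

Consider $n$ fermionic modes per site, that is, $2n$ Majorana operators $\gamma_k$ per site. Up to a constant, every quadratic Hamiltonian, with or without pairing terms, has the form
\begin{equation}\label{H:eq}
H=\frac14\sum_{k,l}h_{kl}\gamma_k\gamma_l,
\end{equation}
where $h$ is a Hermitian, purely imaginary matrix on $\ell^2(\La;\C^{2n})$. If $H$ conserves the particle number and has one-particle Hamiltonian $h_0$, then an on-site change of basis turns $h$ into $h_0\oplus(-\overline{h_0})$.

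Let $\varrho_T:=e^{-H/T}/\tr e^{-H/T}$, and let $\varrho_0$ be the limit as $T\downarrow0$. A \textit{purification} of $\varrho_T$ is a vector $\Xi=\sum_I\Xi_I\,\theta'^I$, with auxiliary variables $\theta'$, such that $\sum_I|\Xi_I\ru\lu\Xi_I|=\varrho_T$.

\begin{thm}\label{state:thm}
Let $d\ge2$. Suppose that $h$ in \eqref{H:eq} has a symbol $h(\xi)$ which is a Hermitian trigonometric polynomial of degree at most $r_0$, with $\|h(\xi)\|\le1$. Let $L\ge3$, $T\ge0$, $\e\in(0,1)$, and put $\ell:=2+\min\{L,T^{-1},\Delta^{-1}\}$.
\begin{enumerate}
\item There are a purification $\Xi$ of $\varrho_T$, with $3n$ auxiliary modes per site, and a PEPS $\widetilde\Xi$ such that $\|\Xi-\widetilde\Xi\|\le\e$.
\item For $T=0$ there are a normalised ground state $\Psi$ of $H$ and a PEPS $\widetilde\Psi$, without auxiliary modes, such that $\|\Psi-\widetilde\Psi\|\le\e$.
\end{enumerate}
In both cases the bond dimension satisfies \eqref{main:eq} with $C=C(d,n,r_0)$.
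\end{thm}

\begin{thm}\label{disorder:thm}
Suppose that $h$ in \eqref{H:eq} satisfies Condition \ref{h:cond}. Then both conclusions of Theorem \ref{state:thm} hold with $\ell=L$ and $C=C(n,r_0,C_0)$.
\end{thm}

\begin{cor}\label{anderson:cor}
Let $d=2$, and let $h_0=-\Delta_\La+V-\mu$ be the Anderson Hamiltonian. Here $\Delta_\La$ is the lattice Laplacian, $\mu\in\R$, and the values of $V$ are independent with a common bounded density of compact support. With probability at least $1-1/L$ the conclusions of Theorem \ref{disorder:thm} hold for all $T$ and $\e$, with $C$ depending only on $\mu$ and the density.
\end{cor}

\begin{cor}\label{energy:cor}
Under the assumptions of Theorem \ref{state:thm}, for all $L\ge3$ and $D\ge1$ there is a normalised PEPS of bond dimension at most $D$ whose energy per site exceeds that of the ground state by at most $CD^{-c}$.
\end{cor}

\begin{proof}[Proof of Theorems \ref{state:thm} and \ref{disorder:thm}]
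Add a second copy of the system, with Majorana operators $\gamma_k'$ and Hamiltonian $H'$. With $\mathsf a_k:=(\gamma_k+i\gamma_k')/2$ we have
\[
H+H'=\sum_{k,l}h_{kl}\,\mathsf a_k^*\mathsf a_l,
\]
and the Gibbs state of $H+H'$ restricts to $\varrho_T$. At each site the $\mathsf a_k$ arise from the standard annihilation operators by an orthogonal transformation of the Majorana operators. By choosing the sign of one $\gamma_k'$ we can make its determinant equal to one. It is then implemented by an even on-site unitary, which does not affect the width. So it suffices to purify the Gibbs state of $\sum h_{kl}\mathsf a_k^*\mathsf a_l$ with standard $\mathsf a_k$.

Double the modes once more. Let $\Phi$ be the product state with all old modes filled and all new modes empty, and put $\Xi:=\G(b_T(h))\Phi$, see \eqref{bT:eq}. In an eigenbasis of $h$, with eigenvalues $\lambda_k$, this vector equals
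\[
\prod_k\bigl(f_T(\lambda_k)\theta_k+f_T(-\lambda_k)\theta_k'\bigr)
\]
up to a phase. Hence it is a purification. Let $\widetilde\G$ be the approximation of $\G(b_T(h))$ given by Theorems \ref{multi:thm} and \ref{fermi:thm}, or by Theorem \ref{two:thm}. The latter applies by Cauchy's inequalities in $\mathcal D_T$. Then $\widetilde\Xi:=\widetilde\G\Phi$ proves (1).

For (2), expand in the monomials of all $3n$ auxiliary modes. Since
\[
\sum_I\|\Xi_I-\widetilde\Xi_I\|^2\le\e^2=\e^2\sum_I\|\Xi_I\|^2,
\]
there is an $I$ with $\Xi_I\ne0$ and $\|\Xi_I-\widetilde\Xi_I\|\le\e\|\Xi_I\|$. The vector $\Xi_I$ lies in the range of $\varrho_0$, so it is a ground state. Up to a sign, $\widetilde\Xi_I$ is obtained by extracting one coefficient from each factor $F_x$, so it is a network of the same width. Divide both vectors by $\|\Xi_I\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anderson:cor}]
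Rescale $h_0$ so that $\|h_0\|\le1$. It suffices to verify \eqref{dos:eq} for $h_0$. Let $h_X$ be its restriction to a square $X$ of side $r$. By \cite{GV,BHS}, the probability that $h_X$ has at least $k$ eigenvalues in an interval $I$ is at most $(C|I|r^2)^k/k!$.

Take $I=[-2^i/r,2^i/r]$ and $k=\lceil C'(2^ir+\log L)\rceil$, $i\ge0$. For large $C'$ this probability is at most $e^{-k}$, and its sum over all $i$ and $X$ is at most $1/L$. Outside these events,
\[
\tr(1+r^2h_X^2)^{-1}\le C(r+\log L).
\]
Now $1_{[-1/r,1/r]}(h_0)\le2\re(1+irh_0)^{-1}$. Removing the hopping terms across the boundary of $X$ changes $(1+irh_0)^{-1}$ by an operator of rank at most $Cr$ and norm at most $2$. This gives \eqref{dos:eq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{energy:cor}]
It suffices to achieve the error $C/r$ per site with width $C\log r$, for each integer $r\ge3$. If $L\le r^2$, use Theorem \ref{state:thm}(2) with $\e=1/r$.

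Otherwise pack $\lfloor L/r\rfloor^d$ cubes of side $r$ into $\La$. Then $H$ differs by at most $CL^d/r$ in norm from the sum of the periodic Hamiltonians of the cubes. On each cube take the normalised PEPS of Theorem \ref{state:thm}(2) with $\e=1/r$, and leave the other sites empty. By \eqref{subst:eq}, a pair on a periodic edge of a cube can be passed back along the corresponding line of the cube. This only doubles the width.
\end{proof}

\section{Lower bounds}\label{lower:sect}

Consider the one-particle symbol $h_0(\xi)=(2d)^{-1}\bigl(\mu-\sum_i\cos2\pi\xi_i\bigr)$ with $|\mu|<d$. We take $\mu$ transcendental, so that the ground state $\Psi$ is unique for all $L$. Constants may now depend on $\mu$. The first part of the next theorem is the familiar entropic obstruction \cite{Wolf,GK}. The second is a higher-dimensional form of the result of \cite{FC}.

\begin{thm}\label{lower:thm}
Let $L$ be large, and let $\Phi$ be a normalised PEPS of bond dimension $D$ with $|\lu\Psi,\Phi\ru|\ge1/2$. Then $\log D\ge c\log L$. If $\Phi$ is a Gaussian state, then $\log D\ge c\log^2L$.
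\end{thm}

\begin{proof}
Let $X:=\{1\le x_1\le L/2\}$, let $P$ be the Fermi projection, and put $B:=1_XP(1-1_X)$. This operator is a direct sum over the transverse momenta. For at least $cL^{d-1}$ of them the fibre of $P$ has the convolution kernel $\sin(\omega x)/(L\sin(\pi x/L))$, with $c\le\omega\le\pi-c$. We claim that the corresponding fibres $B_\omega$ satisfy
\begin{equation}\label{sing:eq}
\mathsf s_m(B_\omega)\ge\tfrac14e^{-4\pi^2m/\log L}\ge\tfrac14L^{-1/4},\qquad m\le(4\pi)^{-2}\log^2L.
\end{equation}

Let $g$ be a unit vector in the span of the first $m$ Dirichlet eigenfunctions of $[\frac12\log L,\frac34\log L]$, extended by zero. Put $u(x):=x^{-1/2}g(\log x)$. Then $|u|+x|u'|\le x^{-1/2}\log^CL$, and $\sum|u(x)|^2=1+O(L^{-1/3})$.

Between the sites $x$ and $-y$, with $x,y$ in the support of $u$, the kernel equals $\sin(\omega(x+y))/(\pi(x+y))$, up to an operator of norm $O(L^{-1/2})$. Sum it against $\overline{u(x)}u(y)e^{-i\omega(x+y)}$. The term containing $e^{-2i\omega(x+y)}$ is $O(L^{-1/3})$, by summation by parts. In the other term the sum may be replaced by the integral, with the same error. That integral has modulus
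\[
\frac1{2\pi}\iint\frac{\overline{u(x)}u(y)}{x+y}\,dx\,dy=\frac12\int\frac{|\hat g(k)|^2}{\cosh\pi k}\,dk\ge\frac12e^{-\pi\|g'\|},
\]
by Jensen's inequality. Here $\hat g(k)=(2\pi)^{-1/2}\int e^{-iks}g(s)ds$. Since $\|g'\|\le4\pi m/\log L$, the min-max principle gives \eqref{sing:eq}.

Let $\nu_i$ be the eigenvalues of $1_XP1_X$. The largest eigenvalue of the restriction of the state $\Psi$ to $X$ is
\[
\prod_i\max\{\nu_i,1-\nu_i\}\le\exp\bigl(-\|B\|_{\GS_2}^2\bigr)\le\exp(-cL^{d-1}\log L),
\]
by \eqref{sing:eq}. The Schmidt rank of $\Phi$ is at most $D^{2L^{d-1}}$. The product of these two numbers is at least $|\lu\Psi,\Phi\ru|^2$, which proves the first claim.

Now let $\Phi$ be Gaussian. We use two standard facts about the Majorana covariance matrices $\mathsf M,\mathsf M'$ of $\Psi,\Phi$, which are orthogonal. First, $|\lu\Psi,\Phi\ru|^4=\det\frac12(\mathsf M+\mathsf M')$, see \cite{BG}. Hence
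\[
2^{-8}\le\det\bigl(1-\tfrac14|\mathsf M-\mathsf M'|^2\bigr)\le\exp\bigl(-\tfrac14\|\mathsf M-\mathsf M'\|_{\GS_2}^2\bigr).
\]
Second, if $\Phi$ has Schmidt rank $2^r$, then the block of $\mathsf M'$ between $X$ and its complement has rank $2r$, see \cite{BR}. So this rank is at most $4L^{d-1}\log_2D$.

The corresponding block of $\mathsf M$ has the singular values $2\mathsf s_i(B)$, each twice. By \eqref{sing:eq}, at least $cL^{d-1}\log^2L$ of them are at least $\frac12L^{-1/4}$. If $\log D$ were less than a small multiple of $\log^2L$, then $\|\mathsf M-\mathsf M'\|_{\GS_2}^2\ge cL^{d-3/2}$. This is impossible for large $L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKE} T.~Barthel, M.~Kliesch, J.~Eisert, \emph{Real-space renormalization yields finite correlations}, Phys. Rev. Lett. \textbf{105} (2010), 010502.

\bibitem{BA} M.~Baumslag, F.~Annexstein, \emph{A unified framework for off-line permutation routing in parallel networks}, Math. Systems Theory \textbf{24} (1991), 233--251.

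\bibitem{BHS} J.~Bellissard, P.D.~Hislop, G.~Stolz, \emph{Correlation estimates in the Anderson model}, J. Stat. Phys. \textbf{129} (2007), 649--662.

\bibitem{BR} A.~Botero, B.~Reznik, \emph{BCS-like modewise entanglement in fermion Gaussian states}, Phys. Lett. A \textbf{331} (2004), 39--44.

\bibitem{BG} S.~Bravyi, D.~Gosset, \emph{Complexity of quantum impurity problems}, Comm. Math. Phys. \textbf{356} (2017), 451--500.

\bibitem{DGM} I.~Daubechies, A.~Grossmann, Y.~Meyer, \emph{Painless nonorthogonal expansions}, J. Math. Phys. \textbf{27} (1986), 1271--1283.

\bibitem{DR} J.~Dubail, N.~Read, \emph{Tensor network trial states for chiral topological phases in two dimensions and a no-go theorem in any dimension}, Phys. Rev. B \textbf{92} (2015), 205307.

\bibitem{EV} G.~Evenbly, G.~Vidal, \emph{Class of highly entangled many-body states that can be efficiently simulated}, Phys. Rev. Lett. \textbf{112} (2014), 240502.

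\bibitem{FC} A.~Franco-Rubio, J.I.~Cirac, \emph{Gaussian matrix product states cannot efficiently approximate critical systems}, Phys. Rev. B \textbf{106} (2022), 235136.

\bibitem{GE} Y.~Ge, J.~Eisert, \emph{Area laws and efficient descriptions of quantum many-body states}, New J. Phys. \textbf{18} (2016), 083026.

\bibitem{GK} D.~Gioev, I.~Klich, \emph{Entanglement entropy of fermions in any dimension and the Widom conjecture}, Phys. Rev. Lett. \textbf{96} (2006), 100503.

\bibitem{GV} G.M.~Graf, A.~Vaghi, \emph{A remark on the estimate of a determinant by Minami}, Lett. Math. Phys. \textbf{79} (2007), 17--22.

\bibitem{GVW} Z.-C.~Gu, F.~Verstraete, X.-G.~Wen, \emph{Grassmann tensor network states and its renormalization for strongly correlated fermionic and bosonic states}, arXiv:1004.2563.

\bibitem{HSW} J.~Haegeman, B.~Swingle, M.~Walter, J.~Cotler, G.~Evenbly, V.B.~Scholz, \emph{Rigorous free-fermion entanglement renormalization from wavelet theory}, Phys. Rev. X \textbf{8} (2018), 011003.

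\bibitem{Has} M.B.~Hastings, \emph{Solving gapped Hamiltonians locally}, Phys. Rev. B \textbf{73} (2006), 085115.

\bibitem{Isr} A.~Israel, \emph{The eigenvalue distribution of time-frequency localization operators}, arXiv:1502.04404.

\bibitem{KSVC} C.V.~Kraus, N.~Schuch, F.~Verstraete, J.I.~Cirac, \emph{Fermionic projected entangled pair states}, Phys. Rev. A \textbf{81} (2010), 052338.

\bibitem{LSS14} H.~Leschke, A.V.~Sobolev, W.~Spitzer, \emph{Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof}, Phys. Rev. Lett. \textbf{112} (2014), 160403.

\bibitem{LSS} H.~Leschke, A.V.~Sobolev, W.~Spitzer, \emph{Trace formulas for Wiener--Hopf operators with applications to entropies of free fermionic equilibrium states}, J. Funct. Anal. \textbf{273} (2017), 1049--1094; arXiv:1605.04429.

\bibitem{MRS} F.~Marceca, J.L.~Romero, M.~Speckbacher, \emph{Eigenvalue estimates for Fourier concentration operators on two domains}, Arch. Ration. Mech. Anal. \textbf{248} (2024), 35.

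\bibitem{MSVC} A.~Moln\'ar, N.~Schuch, F.~Verstraete, J.I.~Cirac, \emph{Approximating Gibbs states of local Hamiltonians efficiently with projected entangled pair states}, Phys. Rev. B \textbf{91} (2015), 045138.

\bibitem{MSVH} Q.~Mortier, N.~Schuch, F.~Verstraete, J.~Haegeman, \emph{Tensor networks can resolve Fermi surfaces}, Phys. Rev. Lett. \textbf{129} (2022), 206401.

\bibitem{RY} N.~Roytwarf, Y.~Yomdin, \emph{Bernstein classes}, Ann. Inst. Fourier \textbf{47} (1997), 825--858.

\bibitem{VC04} F.~Verstraete, J.I.~Cirac, \emph{Renormalization algorithms for quantum many-body systems in two and higher dimensions}, arXiv:cond-mat/0407066.

\bibitem{VC06} F.~Verstraete, J.I.~Cirac, \emph{Matrix product states represent ground states faithfully}, Phys. Rev. B \textbf{73} (2006), 094423.

\bibitem{Wolf} M.M.~Wolf, \emph{Violation of the entropic area law for fermions}, Phys. Rev. Lett. \textbf{96} (2006), 010404.

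\end{thebibliography}

\end{document}
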